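\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbD}{\mathbb{D}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\db}{\bar\partial}
\newcommand{\ex}{\mathcal{E}}
\newcommand{\hex}{\widehat{\mathcal{E}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\allowdisplaybreaks

\begin{document}

\title[Duality, quasicircles, and the corona problem]{Duality,
Quasicircles, and the Corona Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 30H80; Secondary 30C62, 47A57}
\keywords{Corona problem, Toeplitz corona problem, quasicircle, Denjoy domain}

\begin{abstract}
We prove the corona theorem for the complement of an arbitrary closed
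subset of an arbitrary quasicircle. Thus the theorem of Garnett and
Jones~\cite{GJ} on Denjoy domains remains true after any quasiconformal
deformation of the sphere. No smoothness or rectifiability is required of
the curve, and no thickness is required of the set. Special cases are all
closed subsets of Lipschitz graphs and the square of the middle-thirds
Cantor set. For the corresponding subalgebras of $H^\infty$ we obtain a
Toeplitz corona theorem with a single positivity condition.
\end{abstract}

\maketitle

\section{Introduction}
The corona theorem is said to hold on a Riemann surface $\Omega$ if
$\Omega$ is dense in the maximal ideal space of $H^\infty(\Omega)$.
Equivalently, whenever $f_1,\dots,f_N\in H^\infty(\Omega)$ and
$\max_i|f_i|$ is bounded below, the equation $\sum f_ig_i=1$ has a solution
in $H^\infty(\Omega)$. Carleson~\cite{C} proved this for the disk. It fails
on a surface constructed by Cole~\cite{Ga}, and counterexamples in the ball
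and the polydisk have recently been announced~\cite{PWY}. Among infinitely
connected plane domains, the central positive result is that of Garnett and
Jones~\cite{GJ}. It covers the Denjoy domains, whose complement lies in a
line.

Arveson~\cite{Ar} replaced the pointwise hypothesis by an operator
inequality. Raghupathi and Wick~\cite{RW} carried his theorem over to
weak$^*$-closed subalgebras of $H^\infty$, and so to Riemann surfaces, by
imposing one inequality on each cyclic subspace. On a finite surface they
showed that one inequality suffices, because the cyclic subspaces are
uniformly similar. Their argument depends on the fundamental group being
finitely generated.

The objective of this paper is to prove the corona theorem itself, and with
it the Toeplitz corona theorem with one inequality, for every
quasiconformal deformation of a Denjoy domain. The proof in~\cite{GJ} rests
on the symmetry $f(z)\mapsto\overline{f(\bar z)}$, which is no longer
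available. Nor can the result be transported by the deformation, since a
quasiconformal map can take a removable set to a set of positive analytic
capacity.

\subsection{Notation}
A $K$-quasicircle is the image of a circle under a $K$-quasiconformal map
of the sphere $\widehat\bbC$. Functions may take values in a
finite-dimensional Hilbert space, with norm $|\cdot|$. Integrals are taken
with respect to area, or arc length on curves. The \emph{$F$-length} of a
curve is the integral of $|F|$ along it. The letters $C$ and $c$ denote
large and small constants that depend only on $K$, $N$ and $\delta$. The
letter $A$ denotes an absolute constant.

\subsection{Statement of main results}
\begin{thm}\label{main}
Let $E$ be a closed subset of a $K$-quasicircle and let
$\Omega=\widehat\bbC\setminus E$. Suppose that
$f_1,\dots,f_N\in H^\infty(\Omega)$ and $0<\delta\le\max_i|f_i|\le1$ on
$\Omega$. Then there are $g_1,\dots,g_N\in H^\infty(\Omega)$ such that
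\[
f_1g_1+\dots+f_Ng_N=1,\qquad \|g_i\|_\infty\le C(K,N,\delta).
\]
\end{thm}

Suppose that such an $\Omega$ is the quotient of $\bbD$ by a Fuchsian
group. Let $\mathcal A\subset H^\infty$ be the algebra of invariant
functions and let $\mathcal H$ be its closure in $H^2$.

\begin{cor}\label{toep}
Let $f_1,\dots,f_N$ lie in the unit ball of $\mathcal A$. If
$\sum M_{f_i}M_{f_i}^*\ge\delta^2I$ on $\mathcal H$, then $\sum f_ig_i=1$
for some $g_i\in\mathcal A$ of norm at most $C(K,N,\delta)$.
\end{cor}

The paper is organized as follows. In Section~\ref{dual} we reduce
Theorem~\ref{main} to an inequality for a test function $h$. Carleson's
theorem gives a solution on each side of the curve. We shall patch these
with polynomials in $f$ that solve the equation modulo auxiliary
polynomials $r_i(f_i)$, chosen at each place and scale so that $hr_i(f_i)$
is small. Section~\ref{rank} contains the stopping time argument that
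produces such polynomials. It loses a power of the logarithm of the size of
$h$. In Section~\ref{near} we show that after one such polynomial has been
inserted, the product cannot be extremely large near the curve and small on
both sides of it. This controls the logarithm when the stopping time
argument is applied a second time, in Section~\ref{proof}.
Section~\ref{apps} contains the applications.

Earlier extensions of~\cite{GJ} require either a smooth curve or a thick
set. Moore~\cite{Mo} treated subsets of $C^{1+\alpha}$ curves, and
Enr\'iquez-Salamanca and Gonz\'alez~\cite{EG} treated certain smooth
quasicircles. NewDelman~\cite{ND} treated homogeneous subsets of Lipschitz
graphs, extending~\cite{C2}. Other classes of domains appear in
Jones--Marshall~\cite{JM} and in Handy~\cite{Ha}, who considered square
Cantor sets whose relative gaps tend to zero.

Several devices below have classical models. Lemma~\ref{schatten} is a local
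form of the uniform convexity of Schatten norms~\cite{BCL}. The products in
Lemma~\ref{mp} imitate the damping factors of Jones~\cite{Jo}. The proof of
Theorem~\ref{nt} uses Domar's method~\cite{Do} and the length-area
principle.

\section{The dual problem}\label{dual}
\subsection{Quasicircles}
After a M\"obius transformation the curve is $\Gamma=\Phi(\bbR)$, where
$\Phi$ is a $K$-quasiconformal map of $\bbC$. It is enough to find bounded
solutions on $\bbC\setminus E$. We use the following standard
facts~\cite{GH}. The map $\Phi$ is quasisymmetric, and after rescaling
$\Phi$ and $\Phi^{-1}$ are H\"older continuous of order $1/K$ on bounded
sets. The curve $\Gamma$ is porous. Its two sides are uniform domains, and
their Riemann maps from a half-plane that fix $\infty$ are quasisymmetric.
All constants here depend only on $K$.

\subsection{Reformulation as a distance problem}
Write $x\cdot y=\sum x_iy_i$ and $x\wedge y=(x_iy_l-x_ly_i)_{i<l}$. If
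$f\cdot g=f\cdot g'=1$, then
\begin{equation}\label{wedge}
(g-g')\cdot x=(g\wedge g')\cdot(x\wedge f).
\end{equation}
Let $\varphi=\bar f/|f|^2$. Given $k\in C_c^\infty(\bbC\setminus E,\bbC^N)$,
put $h=k\wedge f$ and $M=\int|\db h|$. It suffices to prove
\begin{equation}\label{goal}
\Big|\int\varphi\cdot\db k\Big|\le CM.
\end{equation}
Indeed, the Hahn--Banach theorem then gives a bounded antisymmetric matrix
function $X$ with $\int(\varphi+Xf)\cdot\db k=0$ for all $k$. The function
$g=\varphi+Xf$ is analytic by Weyl's lemma, and $f\cdot g=1$. From now on
$k$ is fixed. After a dilation, its support has diameter at most $1$.

\subsection{Squares and summable families}
A \emph{square} is a set $Q=z_Q+[-\ell_Q,\ell_Q]^2$ whose size $\ell_Q$ is
a power of $2$ and whose center $z_Q$ lies in $\ell_Q\bbZ^2$. Its
concentric dilates are denoted $tQ$. Let $\phi_Q$ be the product of tent
functions that is supported on $Q$ and equals $1$ at $z_Q$. The $\phi_Q$ of
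one size sum to $1$.

If $\ell_{Q'}=2^{-n}\ell_Q$, we say that $Q'$ has \emph{depth} $n$ relative
to $Q$. Summing over one depth gives
$\phi_Q=\sum\phi_Q(z_{Q'})\phi_{Q'}$. The squares with a nonzero
coefficient are the \emph{descendants} of $Q$, or its \emph{children} when
$n=1$. They satisfy $tQ'\subset tQ$ for $t\ge1$. We write $Q'\sim Q$ if
$\ell_{Q'}=\ell_Q$ and $z_{Q'}\in5Q$.

A \emph{$\Gamma$-square} is a square for which $2Q$ meets $\Gamma$. By
porosity there is $\alpha\in(0,1/100)$ such that a fixed dilate of any
square contains $O(2^{(2-2\alpha)n})$ $\Gamma$-squares of depth $n$.

We use $b(Q)$ for any family of nonnegative numbers whose sum over the
$\Gamma$-squares is at most $CM$. Like $C$, the family $b$ may change from
line to line, and it changes only finitely many times. The following rules
will often be used without comment.

\begin{lemma}\label{rules}
Let $Q$ be a $\Gamma$-square and let $\nu$ be a vector measure of mass at
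most $CM$.
\begin{enumerate}
\item The sum of $b(Q')$ over the $\Gamma$-squares of depth $n$ centered in
$CQ$ is at most $(n+1)^2b(Q)$. All squares may be included if the original
family is summable over all squares.
\item The sum of $(\ell_Q/\ell_R)^{2-\alpha}b(R)$ over the $\Gamma$-squares
$R$ with $\ell_R\ge\ell_Q$ and $z_Q\in CR$ is at most $b(Q)$.
\item The sum of $|\nu|(Q')$ over the squares of depth $n$ centered in $CQ$
that are not $\Gamma$-squares is at most $(n+1)^2b(Q)$.
\item Let $\|\cdot\|\le C|\cdot|$ be a norm. For every square $P$, summing
over depth $n$,
\[
\sum\phi_P(z_{P'})\|\nu(\phi_{P'})\|-\|\nu(\phi_P)\|\le(n+1)^3b(P),
\]
where $b$ is summable over all squares.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), add the sums in question with weights $(n+1)^{-2}$. Part (2)
follows from porosity. For (3), apply (1) to the mass of $\nu$ on the part
of $CQ'$ at distance at least $\ell_{Q'}$ from $\Gamma$. For (4), the sum
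of $\|\nu(\phi_P)\|$ over the squares of size $2^{-i}$ increases with $i$
and is at most $CM$. So the left side, summed over all $P$, is at most
$CnM$. Now add with weights $(n+1)^{-3}$.
\end{proof}

\subsection{The Cauchy transform}
Fix $p=16/9$ and $s=1/100$. Let $F$ be bounded, and suppose that
$\nu=\db F$ is a measure of mass at most $CM$. Define
\[
a(Q,F)=\ell_Q^{-1/8}\|F\|_{L^p(20Q)},\qquad
o_j(Q,F)=\inf_{\deg\pi<j}a(Q,F-\pi),
\]
where $\pi$ is a polynomial in $z$. Note that
$\ell_Q^{-1}\int_{20Q}|F|\le Ca(Q,F)$. Define $\hat a$ and $\hat o$ like
$a$ and $o_1$, with $50Q$ in place of $20Q$. Finally let
$\sigma(P,F)=\sum_{n\ge0}2^{-sn}\sum|\nu(\phi_{P'})|$, where the inner sum
is over the squares of depth $n$ centered in $5P$.

\begin{lemma}\label{cauchy}
Let $\ell_P\le1$ and let $\eta$ be smooth and supported in $3P$, with
$|\eta|+\ell_P|\nabla\eta|\le C$. Let $F_1$ be the Cauchy transform of
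$\eta\nu$ and put $\sigma=\sigma(P,F)$. On a disk of radius $C$ about $z_P$
we have $\|F_1\|_p\le C\sigma$. If $F$ is smooth and $\tau\ge1$, then also
$\int|F_1|^2\le C\tau\sigma^2$ after removal of finitely many disks whose
radii satisfy $\sum\rho^{1/8}\le C/\tau$.
\end{lemma}
\begin{proof}
Let $\psi$ be H\"older continuous of order $s$. Expanding $\psi\eta$ into
differences of successive piecewise bilinear interpolants gives
$|\nu(\psi\eta)|\le C\|\psi\|_{C^s}\sigma$. The Cauchy transform maps
$L^{p'}$ locally into $C^{1/8}$, so the first claim follows by duality.

Let $\mathbb E_n$ denote averaging over the disjoint dyadic cubes of side
$2^{-n}$. If $|\psi|\le1$ has bounded support and $\mathbb E_n\psi=0$, its
Cauchy transform is $O((n+1)2^{-n})$ and has modulus of continuity
$O(t\log(1/t))$. Hence
$\|F_1-\mathbb E_nF_1\|_1\le C\sigma2^{-(1-2s)n}$. Remove the cubes on
which the mean of $|F_1-\mathbb E_nF_1|$ exceeds $\tau\sigma2^{(1-3s)n}$.
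There are at most $C2^{5sn}/\tau$ of them, and none for large $n$. On the
remaining set
$\int|\mathbb E_{n+1}F_1-\mathbb E_nF_1|^2\le C\tau\sigma^22^{-sn}$. Now
sum the $L^2$ norms over $n$.
\end{proof}

Rescale and take $\eta=1$ on $2P$, so that $F-F_1$ is analytic there. We
record three consequences. First, Lemma~\ref{rules}(4) and integration by
parts give $\sigma(P,F)\le C\ell_P^{-1}\int_{6P}|F|+b(P)$. Therefore
\begin{equation}\label{rh}
\hat a(Q,F)\le C\ell_Q^{-1}\int_{60Q}|F|+b(Q),
\end{equation}
with $b$ summable over all squares.

Second, let $P$ be a descendant of $R$ of depth $3$, and let $Q$ be a
descendant of $P$ whose depth relative to $R$ is $t\ge10$. Taylor's theorem
for $F-F_1$ gives
\begin{equation}\label{rec}
o_j(Q,F)\le C_j2^{-(j+1)t}o_j(R,F)+C_{j,t}\,\sigma(P,F).
\end{equation}

Third, take $j=1$ and a fixed large $t$, sum \eqref{rec} using porosity,
and iterate. This yields
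\begin{equation}\label{sumrec}
\sum_{Q'}o_1(Q',F)\le C2^{-\alpha n}\hat o(Q,F)
+C\sum_{i\ge0}2^{-\alpha|n-i|}\sum_{Q''}|\nu(\phi_{Q''})|.
\end{equation}
Here $Q'$ runs over the $\Gamma$-squares of depth $n$ for which $20Q'$
meets $3Q$, and $Q''$ over the squares of depth $i$ centered in $50Q$.

\section{Matrix functions of rank one}\label{rank}
In this section $U$ is a bounded, compactly supported matrix function of
rank at most one at each point, and $\nu=\db U$ is a measure of mass at
most $CM$. The matrices have bounded order, and we pad them with zeros to
make them square. Put $S_Q=\nu(\phi_Q)$.

\subsection{The excess}
Let $\|\cdot\|_1$ be the trace norm. For a contraction $V$ define
\[
\ex(X,V)=\|X\|_1-\re\tr V^*X,\qquad \ex(Q,V)=\ex(S_Q,V).
\]
The excess $\ex$ is nonnegative and sublinear in $X$. Let $\hex(Q,V)$ be
the sum of $\ex(Q',V)$ over the squares of size $\ell_Q$ centered in $50Q$.
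By Lemma~\ref{rules}(4), at depth $n$ we have
\begin{equation}\label{down}
\sum\phi_Q(z_{Q'})\ex(Q',V)\le\ex(Q,V)+(n+1)^3b(Q),
\end{equation}
where $b$ does not depend on $V$.

A \emph{label} is a partial isometry $V$ of rank at most two. Put
$X_V=(I-VV^*)X(I-V^*V)$. Since $V+Z_V$ is a contraction whenever $Z$ is, we
have $\|X_V\|_1\le\ex(X,V)$. In particular,
\begin{equation}\label{sig}
\sigma(P,U_V)\le C\sum_{Q\sim P}\ex(Q,V)+b(P).
\end{equation}

\begin{lemma}\label{schatten}
Let $m$ be odd and let $\|\cdot\|$ be the Schatten norm of exponent
$1+1/m$. Let $S\ne0$ be diagonal with entries $s_i\ge0$, and let
$d\ge e^{-m}\|S\|$. Put $d_i=s_i+d$, $Y=(S/\|S\|)^{1/m}$, and
\[
|X|_*=\max_{i,l}\frac{|X_{il}|}{\sqrt{d_id_l}},\qquad
\mu(X)=\frac{\|X\|}{\|S\|},\qquad \mathcal B(X)=\|X\|-\re\tr YX.
\]
\begin{enumerate}
\item If $0<\epsilon\le1$, then
$|X-\mu(X)S|_*\le C\epsilon\mu(X)+2m\mathcal B(X)/(\epsilon d)$.
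\item If $\ex(S,V)\le Cd$, then $\ex(X,V)\le C\ex(X,I)+Cd|X|_*$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Normalize $\|S\|=1$. Let $Z$ have one nonzero entry $z$, in position
$(l,i)$, with $|z|\le1/m$. The dual exponent $m+1$ is even, so
$\tr|Y+Z|^{m+1}$ can be multiplied out. Since $(d_i+d_l)^{1/m}$ is at least
$Y_{ii}$, $Y_{ll}$ and $1/e$, the terms of degree at least two in $Z$ total
at most $Cm^2|z|^2(d_i+d_l)$. So the dual norm of $Y+Z$ is at most
$1+\re\tr SZ+Cm|z|^2(d_i+d_l)$. Pairing with $X$ and choosing $\arg z$
gives
\[
|z|\,|X_{il}-\mu(X)S_{il}|\le\mathcal B(X)+Cm|z|^2(d_i+d_l)\mu(X).
\]
Take $|z|=\epsilon\sqrt{d_id_l}/(m(d_i+d_l))$.

(2) Let $H=I-(V+V^*)/2$. Then $0\le H\le2$ and $\sum H_{ii}s_i\le Cd$.
Hence $|H_{il}|\le Cd/\sqrt{d_id_l}$ and $|\tr HX|\le Cd|X|_*$. Write
$X=\Theta P$ with $\Theta$ unitary and $P\ge0$. The squared
Hilbert--Schmidt norm of $(I-\Theta)P^{1/2}$ is $2\ex(X,I)$, and both $H^2$
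and $(I-V)^*(I-V)$ are at most $2H$. With $y=\tr HP$, the Cauchy--Schwarz
inequality gives
\[
y\le|\tr HX|+2\sqrt{y\,\ex(X,I)},\qquad
\ex(X,V)\le\ex(X,I)+y+2\sqrt{y\,\ex(X,I)}.
\]
These imply the claim.
\end{proof}

Let $\epsilon_1$ be a small constant, to be fixed below, and let $C_1$ be a
large one depending on it. A $\Gamma$-square $Q$ is \emph{ripe} for the
label $V$ if $\ex(Q,V)>0$ and there is a label $V'$ such that
\begin{equation}\label{ripe}
\begin{gathered}
\hex(Q,V')\le\epsilon_1\ex(Q,V),\\
\hex(Q,V)+\hat o(Q,U_V)+\hat o(Q,U_{V'})\le C_1\ex(Q,V).
\end{gathered}
\end{equation}
The next lemma is the only place where the rank of $U$ is used.

\begin{lemma}\label{ripen}
Let $Q$ be a $\Gamma$-square and $V$ a label with $d_0=\ex(Q,V)>0$. Put
$\Lambda=\log\big(3+(d_0\ell_Q)^{-1}\int_{4Q}|U|\big)$. For some
$n\le C\Lambda$,
\[
d_0\le C\Lambda^A\Big(b(Q)+\sum\ex(Q',V)\Big),
\]
where the sum is over the squares $Q'\subset3Q$ of depth $n$ that are ripe
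for $V$.
\end{lemma}
\begin{proof}
We may assume that $\Lambda^Ab(Q)$ is as small a multiple of $d_0$ as we
please. Apply Lemma~\ref{rules}(4) to each norm in Lemma~\ref{schatten} and
add the resulting families with weights $m^{-2}$. The errors arising below
from Lemma~\ref{rules} are then bounded by $b(Q)$ times fixed powers of
$\Lambda$ and of the depth. Depths larger than $C\Lambda$ occur only with
the exponential weights in \eqref{sumrec}. All these errors are therefore
negligible, and we omit them.

Consider squares of size about $\ell_Q/(C\Lambda)$. Some descendant of $Q$
of this size has excess at least $cd_0\Lambda^{-2}$, and those in $4Q$ have
excess at most $C\Lambda e^\Lambda d_0$. Start at this descendant. As long
as it is possible, move to a square centered in the $400$-fold dilate of
the current one that has at least twice its excess. After $O(\Lambda)$
moves we stop at a square $Q_1\subset2Q$, with
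$d=\ex(Q_1,V)\ge cd_0\Lambda^{-2}$. It is a $\Gamma$-square by
Lemma~\ref{rules}(3).

Choose $R\subset400Q_1$ of size $256\ell_{Q_1}$ with $\phi_R\ge1/16$ on
$60Q_1$. After unitary changes of basis, $S=S_R$ is diagonal with entries
$s_1\ge s_2\ge\dots\ge0$. We have $\ex(S,V)\le Cd$ and
$cd\le s_1\le e^{C\Lambda}d$. So Lemma~\ref{schatten} applies with
$m\le C\Lambda$ and a small constant $\epsilon$.

At each depth, the sums of $\phi_R(z_{Q'})\mathcal B(S_{Q'})$ and of
$\phi_R(z_{Q'})\ex(S_{Q'},I)$ are the quantities estimated in
Lemma~\ref{rules}(4), and so are negligible. The sum of
$\phi_R(z_{Q'})\mu(S_{Q'})$ is bounded. Thus, summing over the squares of
one depth centered in $50Q_1$,
\begin{equation}\label{parallel}
\sum|S_{Q'}-\mu(S_{Q'})S|_*\le C\epsilon.
\end{equation}
Lemma~\ref{schatten}(2) gives $|S_{Q_1}|_*\ge c$, and so
$\mu(S_{Q_1})\ge c$.

Put $u=U_{11}/s_1$ and $U^\circ=U-uS$. Let $\mathcal F$ be the family of
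$\Gamma$-squares that are descendants of $Q_1$ of depth $n$, where $n$ is a
large multiple of $\Lambda$. By \eqref{rh}, the first term on the right of
\eqref{sumrec} is then negligible for $Q_1$. Measuring $U^\circ$ in the
norm $|\cdot|_*$, we obtain from \eqref{parallel}
\[
\sum_{\mathcal F}o_1(Q',U^\circ)\le C\epsilon,\qquad
\sum_{\mathcal F}\Big|\int u\,\db\phi_{Q'}\Big|\ge c.
\]
Compare the double integrals over $Q'\times Q'$ of
$|U^\circ(z)-U^\circ(z')|_*$ and $|u(z)-u(z')|$. We find two points with
\[
|U^\circ(z)-U^\circ(z')|_*<C\epsilon|u(z)-u(z')|.
\]
Since $U(z)-U(z')$ has rank at most two, the diagonal matrix with entries
$s_i/(s_i+d)$ is within $C\epsilon$ of a matrix of rank at most two. Hence
$s_3\le C\epsilon d$.

Let $V'$ be the projection onto the first two coordinates. Then
$\ex(S,V')\le C\epsilon d$. By \eqref{down}, the sums over $\mathcal F$ of
$\hex(Q',V')$ and $\hex(Q',V)$ are at most $C\epsilon d$ and $Cd$
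respectively. By \eqref{sumrec} at depth $n-2$, the sums of
$\hat o(Q',U_V)$ and $\hat o(Q',U_{V'})$ are at most $Cd$. On the other
hand $\sum_{\mathcal F}\ex(Q',V)\ge d/2$. If $\epsilon$ is small and $C_1$
is large, the ripe squares contribute at least $d/4$ to this last sum.
\end{proof}

\subsection{Systems of cells}
We go through the $\Gamma$-squares of size at most $1$ in order of
decreasing size. We select a square $Q$ if it satisfies a given rule and
$4Q$ meets the boundary of no earlier cell. It then produces an open
\emph{cell} $D=tQ$ with $2\le t\le3$, whose size is defined to be $\ell_Q$.
Cells are nested or disjoint. We regard the plane as a cell, and write
$G_D$ for $D$ with all its subcells removed. Each cell carries a label, and
the plane carries $0$. The \emph{label of a square} $Q$ is that of the
smallest cell of size at least $\ell_Q$ containing $z_Q$.

A square is \emph{free} if $4Q$ meets the boundary of no cell of size at
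least $\ell_Q$. A free $\Gamma$-square must have failed the selection rule.
A \emph{border square} is a $\Gamma$-square for which $20Q$ meets such a
boundary, or which has size $1$. Suppose that $Q$ is a border square of
size less than $1$, and that $V$ is the label of $Q$ or of a non-border
parent or child. Then $20Q$ meets such a boundary that has $V$ on one of
its sides. To see this, move in a straight line to the first one.

We now specify $t$. A square $Q'$ of depth $n$ has
$40Q'\cap\partial(tQ)\ne\emptyset$ only for a set of $t$ of length
$O(2^{-n})$. So we can average over $t$, using \eqref{down},
\eqref{sumrec}, and H\"older's inequality with porosity. Given a bounded
number of labels $V$, we find $t$ such that $|\nu|(\partial D)=0$ and
\begin{align}
\sum_{40Q'\cap\partial D\ne\emptyset}\ex(Q',V)
&\le C\hex(Q,V)+b(Q),\label{g1}\\
\sideset{}{'}\sum o_1(Q',U_V)
&\le C\hat o(Q,U_V)+C\hex(Q,V)+b(Q),\label{g2}\\
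\int_{\partial D}|U_V|+\sideset{}{'}\sum a(Q',U_V)
&\le C\hat a(Q,U_V).\label{g3}
\end{align}
Here $\ell_{Q'}\le\ell_Q$, and the primed sums are over the
$\Gamma$-squares for which $20Q'$ meets $\partial D$. We impose these
inequalities for the labels on both sides of $\partial D$. We also impose
\eqref{g1} for the unitary polar factor $V_0$ of $S_R$, where
$\ell_R=256\ell_Q$ and $\phi_R\ge1/16$ on $50Q$. Note that
$\hex(Q,V_0)\le b(Q)$.

The sum of the tents of depth $n$ supported in $D$ increases to $1_D$.
Taking differences gives $1_D=\sum c_{Q'}\phi_{Q'}$, over the squares in
\eqref{g1}, with $0\le c_{Q'}\le1$ and $c_Q=1$. Moreover
\[
\sum c_{Q'}\|S_{Q'}\|_1-\|\nu(D)\|_1\le\sum c_{Q'}\ex(Q',V_0)\le b(Q).
\]
For the labels on both sides we conclude that
\begin{equation}\label{sharp}
\ex(Q,V)-b(Q)\le\ex(\nu(D),V)\le C\hex(Q,V)+b(Q).
\end{equation}

Finally, take any finite family of cells that includes the plane, and any
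contractions $V_D$. Let $D'$ run over the maximal subcells of $D$ in the
family, and form $G_D$ within the family. Since $\nu(\bbC)=0$, we have the
identity
\begin{equation}\label{pay}
\sum_D\Big(\sum_{D'}\ex(\nu(D'),V_D)+\int_{G_D}\ex(d\nu,V_D)\Big)
=\int\|d\nu\|_1+\sum_D\ex(\nu(D),V_D).
\end{equation}

\begin{prop}\label{stopA}
There is a system of cells with the following properties.
\begin{enumerate}
\item If $Q$ is a free $\Gamma$-square with label $V$ and $\beta>b(Q)$,
then
\begin{equation}\label{log}
\ex(Q,V)\le\beta\log^A\Big(3+\frac1{\beta\ell_Q}\int_{4Q}|U|\Big).
\end{equation}
\item Let $Q$ be a $\Gamma$-square such that $20Q$ meets the boundary of a
cell of size at least $\ell_Q$. If $V$ is the label on either side, then
$o_1(Q,U_V)+\sum_{Q'\sim Q}\ex(Q',V)\le b(Q)$.
\end{enumerate}
\end{prop}
\begin{proof}
Select a square if it is ripe for its current label $V$, and give the new
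cell the label $V'$ from \eqref{ripe}. By \eqref{sharp} and \eqref{pay},
the sum $\Sigma$ of $\ex(Q,V)$ over any initial segment of the selected
squares satisfies $\Sigma\le CM+C\epsilon_1\Sigma$. Fix $\epsilon_1$ so
that $\Sigma\le CM$. On the selected squares, every quantity in
\eqref{ripe} is now at most $b(Q)$. So (2) follows from \eqref{g1} and
\eqref{g2}.

For (1) we apply Lemma~\ref{ripen}. For each ripe square $Q'$ in that
lemma, $4Q'$ meets the closure of a cell of depth at most $n$ relative to
$Q$. A maximal such cell has $V$ as its outside label. If it comes from the
square $P$, then by \eqref{down} the corresponding squares $Q'$ have total
excess at most $\hex(P,V)+(n+1)^3b(P)$. Summing over $P$ gives
$d_0\le\Lambda^Ab(Q)$, which implies \eqref{log}.
\end{proof}

We also need a version in which $U_V$ itself, and not just its oscillation,
is small along the boundaries of the cells.

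\begin{prop}\label{stopB}
Let $U$ be smooth and let $\eta>0$ be a small constant. There is a system
of cells $D$, with labels $V_D$, that has the following properties.
\begin{enumerate}
\item Suppose that $Q$ produces $D$ and that $V$ is the label on either
side of $\partial D$. Then $\hat a(Q,U_V)\le b(Q)$ and \eqref{g3} holds.
\item $\sum_D\int_{G_D}|\db U_{V_D}|\le CM$.
\item For each non-border $\Gamma$-square $R$, with label $V$, one of the
following holds.
\begin{enumerate}
\item There is a function $\mathbf F$ with $|U_V|\le|\mathbf F|\le2|U|$ and
$o_1(R,\mathbf F)\le\eta\,a(R,\mathbf F)+b(R)$.
\item Inequality \eqref{log} holds for every square $Q$ of depth $n$
centered in $3R$ and every $\beta>(n+1)^Ab(R)$.
\end{enumerate}
\end{enumerate}
\end{prop}
\begin{proof}
We alternate two rules. Where the current label is $V$, select the ripe
squares. They produce \emph{provisional} cells, which carry the pair
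$(V,V')$. Where the current label is such a pair, put
$\mathbf F=(U_V,U_{V'})$ and select $Q$ if
\begin{equation}\label{exit}
\hat a(Q,\mathbf F)<C_2\big(\ex(Q,V)+\ex(Q,V')\big).
\end{equation}
These squares produce \emph{final} cells, which carry the label $V'$. The
system in the statement consists of the final cells.

Apply \eqref{pay} to the provisional cells and their labels $V'$. As
before, the quantities in \eqref{ripe} are summable. Next apply \eqref{pay}
to all the cells, using the polar factor of $\nu(D)$ on final cells, and
using first $V$ and then $V'$ on provisional cells. In both cases the right
side is at most $CM$. So the right side of \eqref{exit} is summable over
the selected squares, which gives (1). The integrals in these three
applications of \eqref{pay} give (2).

We turn to (3). If $20R$ meets the boundary of a provisional cell of size
at least $\ell_R$, then (a) follows from \eqref{g2}. Suppose that it does
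not. If $R$ has the single label $V$ in the combined system, we claim (b).
For a free $\Gamma$-square $Q$ lying in no cell smaller than $R$, repeat
the proof of Proposition~\ref{stopA}(1). If $4Q$ meets the closure of a
cell of size between $\ell_Q$ and $\ell_R$, take a maximal one. It is
provisional, and \eqref{down} gives $\ex(Q,V)\le(n+1)^Ab(R)$. The remaining
squares are covered by Lemma~\ref{rules}(3).

Finally suppose that $R$ carries a pair. Follow a chain of ancestors of $R$
up to the first border square $R_0$ of the combined system. There
$o_1(R_0,\mathbf F)\le b(R_0)$. Fix a large $t$, and let $Q'$ and $Q$ be
members of the chain with $Q$ lying $t$ generations below $Q'$. Use
\eqref{rec} and \eqref{sig}. The $\Gamma$-squares occurring in \eqref{sig}
are free, so they fail \eqref{exit}. Also
$a(Q',\mathbf F)\le C2^ta(Q,\mathbf F)+C_to_1(Q',\mathbf F)$. For large
$C_2$ we obtain
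\[
o_1(Q,\mathbf F)\le C4^{-t}o_1(Q',\mathbf F)
+\tfrac12\eta\,a(Q,\mathbf F)+b(Q).
\]
Suppose that $o_1(Q',\mathbf F)\le\eta\,a(Q',\mathbf F)+\beta$. If $\eta$
is small in terms of $t$, it follows that
$o_1(Q,\mathbf F)\le\eta\,a(Q,\mathbf F)+C4^{-t}\beta+b(Q)$. Induction and
Lemma~\ref{rules}(2) give (a).
\end{proof}

\section{An estimate near the curve}\label{near}
\subsection{A maximum principle}
Let $\Sigma=\{\zeta:|\zeta|\le1/2,\ |\arg\zeta|\le\pi/3\}$. On this convex
set $|1-\zeta|\le1-|\zeta|/4$.

\begin{lemma}\label{mp}
Let $F$ be bounded and compactly supported, and let $\db F$ have mass at
most $CM$. For every smooth $\Sigma$-valued function $\chi$ supported in
$20Q$,
\[
\ell_Q^{-1}\int|\chi F|\le C\int|\db\chi||F|+b(Q).
\]
\end{lemma}
\begin{proof}
Take finitely many distinct squares $Q_i$, in order of decreasing size, and
corresponding functions $\chi_i$. Put $F_i=F\chi_i\prod_{l>i}(1-\chi_l)$.
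By telescoping, $\sum_i|\chi_i|\prod_{l>i}|1-\chi_l|\le4$, and the same
holds when one index is deleted. The product rule and Cauchy's formula give
\[
\sum\ell_{Q_i}^{-1}\int|F_i|\le C\sum\|\db F_i\|
\le CM+C\sum\int|\db\chi_i||F|.
\]
Now $\chi_iF=F_i+\chi_i\sum_{l>i}F_l$, and
$\sum_{i\le l}\ell_{Q_i}^{-1}1_{20Q_i}\le C\ell_{Q_l}^{-1}$. So the same
bound holds for $\sum\ell_{Q_i}^{-1}\int|\chi_iF|$. We may therefore take
$b(Q)$ to be the supremum over $\chi$ of
$\ell_Q^{-1}\int|\chi F|-C\int|\db\chi||F|$.
\end{proof}

By mollification we may also take $\chi=1_O\psi$, where $O$ has piecewise
smooth boundary and $\psi:O\to\Sigma$ is analytic. The integral on the
right is then replaced by $\int_{\partial O}|\psi||\widetilde F|$, for any
continuous $\widetilde F$ with $|F|\le|\widetilde F|$.

\subsection{The first polynomials}
Let $\mathbf m$ be the column of the functions $f_i^t$, for $i\le N$ and
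$0\le t\le N^2+2$. Apply Proposition~\ref{stopB} to
$U=(h\otimes\mathbf m)\mathbf m^T$, and call the result the \emph{first
system}.

Let $D$ be a cell with label $V$. If $q_i$ is a polynomial in one variable,
each component of $hq_i(f_i)^2$ has the form $x^TUy$, where $x$ and $y$ are
linear in the coefficients of $q_i$. The conditions $x^TV=0$ and $Vy=0$,
for all components, amount to at most $N^2+2$ linear equations. Choose a
solution $q_i$ of supremum norm $1$ on $\bbD$. Writing
$hq^t=(hq_i(f_i)^t)_{i\le N}$, put
\[
F=hq^2,\qquad W=hq^4.
\]
Then $F$ is a bounded linear image of $U_V$, and
\begin{equation}\label{prod}
|W|\le|F|\le C|h|,\qquad |h||W|\le C|F|^2.
\end{equation}
These functions depend on $D$. Parts (1) and (2) of
Proposition~\ref{stopB} show that, for polynomials $\pi_D$ bounded by $C$
on the polydisk,
\begin{equation}\label{trunc}
\sum_D\big\|\db\big(1_{G_D}\pi_D(f)F\big)\big\|\le CM,\qquad
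a\big(Q,(1-1_{G_D})F\big)\le b(Q).
\end{equation}
In the second inequality $Q$ is a non-border $\Gamma$-square that takes its
label from $D$. We apply \eqref{rh} and Lemma~\ref{mp} to each function
$1_{G_D}W$ and add the resulting families over $D$.

\subsection{The estimate}
Fix $c_0=c_0(K)$ with the following property. For each $\Gamma$-square $Q$,
each side of $\Gamma$ contains a disk of radius $c_0\ell_Q$ that lies in
$3Q$ at distance at least $c_0\ell_Q$ from $\Gamma$. Let $u$ be analytic
off $\Gamma$ with $|u|\le1$, and let $L\ge1$. We say that $u$ is
\emph{$L$-large at $Q$} if, on \emph{each} side, $|u|\ge e^{-L}$ at some
point of such a disk.

The function $v=\log(1/|u|)$ is nonnegative and superharmonic, so its means
over neighboring Whitney disks are comparable. Since both sides are
uniform, there is $C_K\ge2$, depending only on $K$, such that $u$ is then
$C_K^nL$-large at each ancestor $n$ generations above $Q$.

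\begin{thm}\label{nt}
There is $t_0=t_0(K)$ for which the following holds. Let $R$ be a
non-border $\Gamma$-square of the first system, with associated function
$W$. Let the $\Gamma$-square $Q$ be a descendant of $R$ of depth $t_0$. If
$u$ is $L$-large at $Q$, then
\[
\ell_Q^{-1}\int_{10Q}|W|\le e^{CL^2}\big(a(R,|h||u|^3)+b(R)\big).
\]
\end{thm}

\begin{proof}
Normalize so that $\ell_Q=1$ and the expression in parentheses is $1$.

Suppose first that $R$ is in case (a) of Proposition~\ref{stopB}(3). We
have $|\mathbf F|\le C|h|\le e^{CL}$ on a part of $3R$ whose relative area
is bounded below in terms of $K$. If $\eta$ is small in terms of $K$, this
forces $a(R,\mathbf F)\le e^{CL}$, and we are done. So assume case (b).

Let $B(x)=\Phi([-x,x]^2)$. After a real affine change of the variable of
$\Phi$, and for suitable $t_0$, we have $10Q\subset B(1)$ and
$B(4)\subset2R$. Words such as height, left, top and strip refer to the
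coordinates given by $\Phi$. A \emph{crossing} is a polygonal curve in
$B(3)$ from the top to the bottom. Put $\Delta_t=t^{-c_1}$, where $c_1$ is
small in terms of $K$.

\smallskip\noindent\emph{Step 1: estimates away from $\Gamma$.}
Over the part of $B(4)$ at distance at least $w$ from $\Gamma$, we have
$\int(v+|\nabla v|)\le CLw^{-C}$. Also $\int_{B(4)}|h||u|^3\le C$. Taking
$w$ to be a small power of $1/t$ and using porosity gives
\begin{equation}\label{weak}
\operatorname{area}\{z\in B(4):|h|>e^t\}\le Ct^{-c},\qquad t\ge L^2.
\end{equation}

Let $0<y<1$, and consider the translates of a square grid whose mesh is a
small multiple of $y^K$. On each edge $v$ is bounded by its mean plus
$\int|\nabla v|$. By averaging, we find a translate whose edges at heights
of modulus at least $y/4$ have total $h$-length at most
\begin{equation}\label{grid}
\exp(CLy^{-C}).
\end{equation}
Along these edges we can follow, to within $y/10$, any segment at heights
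of modulus at least $y/2$. They meet every curve that runs from height
$\pm y$ to $\pm y/2$. We call paths along them \emph{grid paths}. The
exponents in \eqref{weak} and \eqref{grid} depend only on $K$.

We also need paths that come much closer to $\Gamma$. Let
$\log\lambda\ge CL^2$, and let $J\subset[-2,2]$ be an interval of length
$\Delta=\Delta_{\log\lambda}$. We claim that the strip over $J$ contains a
polygonal curve of $h$-length at most $\lambda^{1/2}$ from the top of
$B(3)$ to within $2\lambda^{-1/100}$ of $\Gamma$, and likewise from the
bottom.

Choose $z_0$ in the upper side, near the image of the midpoint of $J$ and
at distance about $c\Delta^K$ from $\Gamma$, with
$v(z_0)\le L'=CL\Delta^{-C}$. For small $c_1$ we have
$3L'\le(\log\lambda)/100$. Let $\zeta$ map that side conformally onto the
upper half-plane, with $\zeta(z_0)=i$ and $\zeta(\infty)=\infty$. Consider
the component of $\{v+L'\re\sqrt{-i\zeta}<3L'\}$ containing $z_0$. It lies
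in $\{|\zeta|\le18\}$, and so well inside the strip. By the minimum
principle it reaches $\Gamma$. Follow a curve in it until the distance to
$\Gamma$ is $\lambda^{-1/100}$. By Cauchy's estimate,
$|u|\ge\frac12\lambda^{-1/100}$ within $4\lambda^{-1/40}$ of this curve.
Replace the curve by a path in a suitable translate of the grid of mesh
$\lambda^{-1/40}$, and continue to the top by a grid path. This proves the
claim.

\smallskip\noindent\emph{Step 2: between two crossings.}
Consider the crossings of $h$-length at most $e^T$. Let $x_T$ be the
infimum of those $x$ for which one of them lies to the left of $x$. Let
$x_T'$ be the supremum of those $x$ for which one of them lies to the right
of $x$. If there are no such crossings, put $x_T=3$ and $x_T'=-3$. The
intervals $I_T=[x_T,x_T']$, which may be empty, increase with $T$ and
eventually contain $[-2,2]$.

Let $C(L^2+\log T)\le t\le T$. We claim that on
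$\Phi([x_T+3\Delta_t,x_T'-3\Delta_t]\times[-2,2])$,
\begin{equation}\label{split}
F=H+F_1,\qquad |H|\le e^{t/10},\qquad
\int|F_1|+\int_{\bbC\setminus X_T}|F_1|^2\le T^C,
\end{equation}
where $X_T$ is a finite union of disks with $\sum\rho^{1/8}\le1/T$.

Define boxes $B_1\supset B_2$ in the same way, with margins $\Delta_t$ and
$2\Delta_t$ and with heights $2.4$ and $2.2$. Two crossings and two
horizontal grid paths surround $B_1$. So Lemma~\ref{mp}, applied to $h$,
gives $\int_{B_1}|h|\le Ce^T$. Cover $B_2$ by squares $P$ of size about
$c/T$, so that $9P\subset B_1$. By case (b) and \eqref{sig},
$\sigma(P,F)\le T^C$. A partition of unity and Lemma~\ref{cauchy} give
$F_1$ and $X_T$ such that $H=F-F_1$ is analytic and bounded on $B_2$.

By \eqref{weak}, the subharmonic function $\omega=\log^+|H|$ exceeds $\tau$
on a set of area at most $C\tau^{-c}$, for every $\tau\ge t/20$. If
$\omega(z)=2\tau$, the mean value inequality gives a point within
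$C\tau^{-c/2}$ of $z$ at which $\omega\ge4\tau$. This cannot go on forever.
Hence $\omega\le t/10$ at distance $Ct^{-c/2}$ from $\partial B_2$. For
small $c_1$ this proves \eqref{split}.

\smallskip\noindent\emph{Step 3: where there is no short crossing.}
Keep $\lambda$ and $\Delta$ as in Step 1. Let $T_0=\lambda^{c_2}$, with
$c_2$ so small that Step 2 applies to $T=T_0$ and $t=\log\lambda$. Let
$J\subset[-2,2]$ be an interval of length $3\Delta$ that is disjoint from
$I_{T_0}$. We claim that there are a finite union $X$ of closed disks and a
finite union $Y$ of polygonal curves with
\begin{equation}\label{cheap}
\sum\rho^{1/8}\le\lambda^{-c},\qquad
\int_{Y\setminus X}|W|\le C\lambda^{1/2},
\end{equation}
such that $X\cup Y$ joins the top of $B(3)$ to the bottom within the strip
over $J$.

Take the two curves of Step 1 over the middle third of $J$. They end near
points $\Phi(\xi^+)$ and $\Phi(\xi^-)$ of $\Gamma$, which we must join. Let
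$T$ run through the numbers $2^iT_0$, $i\ge0$, until $I_T\supset[-2,2]$. We
put the following into $X$:
\begin{itemize}
\item the sets $X_T$ from Step 2, with $t=T$;
\item the disks of radius $\Delta_T^{16}$ about $\Phi(x)$, for
$x\in\Delta_T\bbZ\cap[-3,3]$;
\item the disks of radius $C\Delta_T^{1/K}$ about $\Phi(x_T)$ and
$\Phi(x_T')$;
\item the disks of radius $C\Delta_{T_0}^{1/K}+2\lambda^{-1/100}$ about
$\Phi(\xi^\pm)$.
\end{itemize}
The first inequality in \eqref{cheap} holds.

For $T>T_0$, call $[x,x+\Delta_T]\subset J$ a \emph{link} if
$x\in\Delta_T\bbZ$, the interval lies in $I_T\setminus I_{T/2}$, and it is
at least $10\Delta_T$ away from $x_T$, $x_T'$, $x_{T/2}$ and $x_{T/2}'$.
The points between $\xi^+$ and $\xi^-$ that lie in no link are mapped into
disks of the third kind. So it suffices to join the disks of the second
kind at the two ends of each link.

Consider the quadrilateral
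$\Phi([x,x+\Delta_T]\times[-\Delta_T,\Delta_T])$. Its two marked arcs are
the parts of the vertical sides at heights between $-y$ and $y$, where
$y=c\Delta_T^{16K}$. They lie in the disks that are to be joined. A curve
joining the other two boundary arcs runs from height at least $y$ to height
at most $-y$. Grid paths of $h$-length at most $e^{T/4}$ extend it to a
crossing over $[x-\Delta_T,x+2\Delta_T]$. By the definition of a link, this
crossing has $h$-length greater than $e^{T/2}$. So the curve itself has
$h$-length at least $\frac12e^{T/2}$.

Let $d(z)$ be the distance from the left marked arc within the
quadrilateral, for the density $|W|1_{\bbC\setminus X}$. Let $d_1$ be the
distance between the two marked arcs. Almost every level set $\{d=\tau\}$
with $0<\tau<d_1$ contains a curve joining the other two arcs. The coarea
formula, \eqref{prod} and \eqref{split} give
\[
\tfrac12e^{T/2}d_1\le\int|h||\nabla d|
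\le C\int_{\bbC\setminus X}|F|^2\le Ce^{T/5}+T^C,
\]
where the integrals are over the quadrilateral. Thus $d_1<e^{-T/4}$. There
are at most $C/\Delta_T$ links for each $T$, so the sum of these distances
is at most $1$. This proves the claim.

\smallskip\noindent\emph{Step 4: iteration.}
Let $\lambda(x)=\int_{B(x)}|W|$. Suppose that $1\le x\le2$,
$\lambda(x)\le\lambda$ and $\log\lambda\ge CL^2$. We shall show that
\begin{equation}\label{iter}
\lambda(x-40\Delta)\le\lambda^{1-c},\qquad\Delta=\Delta_{\log\lambda}.
\end{equation}
Starting from $x=2$, we can then iterate until $\log\lambda<CL^2$. The
numbers $40\Delta$ form a geometric progression, with sum less than $1$ if
$C$ is large. So $\lambda(1)\le e^{CL^2}$, which is the theorem.

Consider the intervals $[x-29\Delta,x-26\Delta]$ and
$[x-6\Delta,x-3\Delta]$. If one of them misses $I_{T_0}$, apply Step 3 to
it. If both meet $I_{T_0}$, then Step 2 gives
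$\int|W|\le C\lambda^{1/10}$ on the box over $[x-20\Delta,x-10\Delta]$.
Averaging over grids then gives a curve across this box from top to bottom,
of $W$-length at most $\lambda^{1/2}$. Do the same near $-x$, and add grid
paths at heights $\pm(x-20\Delta)$. We obtain sets $X$ and $Y$ satisfying
\eqref{cheap} such that $X\cup Y$ contains a continuum in $B(x-2\Delta)$
that surrounds $B(x-31\Delta)$.

By \eqref{rh} and \eqref{trunc}, the $L^p$ norm of $W$ on $B(x-\Delta)$ is
at most $\lambda'=\Delta^{-C}\lambda$. Since $p=16/9$, we can enlarge each
relevant disk of $X$ by a factor of at most $2$ so that its boundary has
$W$-length at most $C\lambda'\rho^{-1/8}$. Take the component of $X\cup Y$
containing our continuum. Let $O$ be the component of its complement that
contains $B(x-32\Delta)$. Then $O$ is simply connected and lies in
$B(x-\Delta)$.

Let $\omega$ be the sum, over the disks, of $\rho^{-3/8}$ times the
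harmonic measure in $O$ of the boundary of the disk. By Beurling's
estimate~\cite{GM}, in a simply connected domain the part of the boundary
lying in a disk of radius $\rho$ has harmonic measure at most
$C(\rho/w)^{1/2}$ at distance $w$ from that disk. Hence
$\omega\le\Delta^{-C}\lambda^{-c}$ on $B(x-35\Delta)$. It follows that,
for a suitable conjugate function, $|\omega+i\tilde\omega|\le1$ on
$B(x-40\Delta)$.

The function $\psi=\frac12(1+\omega+i\tilde\omega)^{-2/3}$ takes values in
$\Sigma$. Its modulus is at least $1/4$ on $B(x-40\Delta)$, and at most
$\rho^{1/4}$ on the circle of radius $\rho$. Lemma~\ref{mp} and
\eqref{trunc} now give
\[
\lambda(x-40\Delta)\le C\lambda^{1/2}+C\lambda'\sum\rho^{1/8}+C.
\]
This proves \eqref{iter}.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proof}
\subsection{The second polynomials}
Let $j=j(K)$ be a large integer, to be fixed below. For each cell $D$ of
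the first system, let $\mathbf n$ be the column of the functions
$q_i(f_i)^2f_i^t$, with $t$ bounded by a large constant. Put
$\widetilde U=(h\otimes\mathbf n)\mathbf n^T$, so that
$|\widetilde U|\le C|W|$. Apply Proposition~\ref{stopA} to
$1_{G_D}\widetilde U$, with $M$ replaced by the mass of its $\db$
derivative. This gives a \emph{second system} for each $D$. By
\eqref{trunc}, the resulting families $b$ may be added over $D$. From now
on $\ex$ refers to these functions.

The \emph{data} of a $\Gamma$-square $Q$ are the cell $D$ from which it
takes its first label, and its label $V$ in the second system for $D$. For
given data put $o(Q)=o_j(Q,\widetilde U_V)$. Call $Q$ \emph{regular} if it
is a border square of neither system. A regular square has the same data as
any regular child of it. If $Q$ is not regular, then
\begin{equation}\label{irreg}
o(Q)+o_j(Q,1_{G_D}\widetilde U_V)+\sum_{Q'\sim Q}\ex(Q',V)\le b(Q),
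\end{equation}
both for the data of $Q$ and for those of any regular parent or child. For
size $1$ this follows from $\|h\|_p\le CM$. For the other border squares of
the first system it follows from Proposition~\ref{stopB}(1), which gives
$a(Q,\widetilde U)\le b(Q)$. In the remaining case use
Proposition~\ref{stopA}(2) and \eqref{trunc}.

Let $r_i=q_i^2\pi_i$, where $\pi_i$ is a polynomial of bounded degree. The
components of $hr_i(f_i)^2$ and $hr_i(f_i)^3$ have the form
$x^T\widetilde Uy$, where $x$ is linear and $y$ is linear or quadratic in
$\pi_i$. Call $r=(r_1,\dots,r_N)$ \emph{admissible} if each $r_i$ has
supremum norm $1$ on $\bbD$ and all these vectors satisfy $x^TV=0$ and
$Vy=0$. In that case
\begin{equation}\label{adm}
o_j(Q,hr^2)+o_j(Q,hr^3)\le Co(Q).
\end{equation}
For each $Q$ there is an admissible $r$ with
\begin{equation}\label{best}
a(Q,hr^2)\le Co(Q).
\end{equation}
Indeed, take a polynomial that best approximates $\widetilde U_V$, and
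require the corresponding polynomial for $hr_i(f_i)^2$ to vanish. Together
with admissibility this imposes $O(N^2j)$ homogeneous equations on $\pi_i$.
They have a nonzero solution once $\pi_i$ has more coefficients than there
are equations. We write $|r|$ for the length of the vector $(r_i(f_i))$.

A \emph{chain} is a sequence of squares that begins with one of size $1$
and in which each square is a child of the one before.

\begin{prop}\label{chain}
One can attach to every chain a tuple $r$ of polynomials, of bounded degree
and supremum norm $1$, with the following properties.
\begin{enumerate}
\item Initially $r=(1,\dots,1)$. When a chain is extended by a square $Q$,
the tuple can change only if $Q$ is a $\Gamma$-square.
\item If it changes from $r$ to $r'$, then
$\ell_Q^{-1}\int_Q|h|(|r|^4+|r'|^4)\le b(Q)$.
\item If a chain ends at a $\Gamma$-square $Q$, then
$\ell_Q^{-1}\int_Q|h||r|^4\le b(Q)+C(k,f)\ell_Q^2$.
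\end{enumerate}
\end{prop}
\begin{proof}
We maintain the following conditions at the last square $Q$ of the chain,
as long as it is a $\Gamma$-square. If $Q$ is regular, then $r$ is
admissible and
\begin{equation}\label{inv}
a(Q,hr^3)\le C_3\,o(Q),
\end{equation}
where $C_3$ is large. If $Q$ is not regular, then $a(Q,hr^3)\le b(Q)$.
These conditions imply (3), since $\widetilde U$ is smooth.

Let $Q^1$ be the square preceding $Q$. Keep $r$ if both squares are regular
and \eqref{inv} still holds. Otherwise choose $r'$ by \eqref{best}, for the
data of $Q$. By \eqref{irreg} the conditions are maintained. The same
inequality gives (2), except when $Q^1$ is regular and \eqref{inv} fails at
$Q$ for the data of $Q^1$. We now treat that case, and use those data
throughout. If $Q$ is not regular, only the term with $r$ remains to be
estimated.

Let $a_i=a(Q,hr^i)$ and $\theta=a_3/a_2\le1$. By \eqref{adm}, $hr^2$ and
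$hr^3$ are within $Ca_3/C_3$ of polynomials $P_2$ and $P_3$ of degree less
than $j$. So $hr^3$ has a fixed fraction of its $L^p$ norm on each disk of
radius $c_0\ell_Q$ in $3Q$. It follows that $u=(r_i(f_i))/\sqrt N$ is
$C\log(2/\theta)$-large at $Q$.

Let $Z$ be the part of $20Q$ where $|r|>\theta^{1/4}$. If $Q$ is regular,
include also the points where $|r'|>\theta^{1/4}$. Then
$a(Q,1_Zhr^2)\le C\theta^{1/2}a_2$, and the same holds for $P_2$. A
polynomial of bounded degree can be this small only on a set of relative
area $O(\theta^c)$. By H\"older's inequality, the terms to be estimated in
(2) are at most
\begin{equation}\label{cost}
C\theta^ca_3\le C\theta^ca(Q^1,hr^3)\le C\theta^co(Q^1).
\end{equation}

Let $Q^1,Q^2,\dots,Q^n$ be the preceding squares of the chain, where $Q^n$
is the first that is not regular. Put
$m_i=b(Q^i)+\sum_{Q'\sim Q^i}\ex(Q',V)$. Iterate \eqref{rec} for
$1_{G_D}\widetilde U_V$ with a fixed large $t$, and use \eqref{sig},
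\eqref{trunc} and \eqref{irreg}. This gives
\[
o(Q^i)\le C\max_{i\le l\le n}2^{-j(l-i)}m_l.
\]
Choose $l\ge1$ to maximize $2^{-jl}m_l$. Then $o(Q^i)\le C2^{j(i-l)}m_l$
for all $i$. We claim that
\begin{equation}\label{ml}
m_l\le L^{2A}b(Q^l),\qquad L=C\,C_K^l\log(2/\theta).
\end{equation}

If $l+t_0\ge n$, this follows from \eqref{irreg} and \eqref{down}.
Otherwise, \eqref{adm} gives
$a(Q^{i+1},hr^3)\le Ca(Q^i,hr^3)+Co(Q^{i+1})$, and so
$a(Q^{l+t_0},hr^3)\le C^lm_l$. Since $u$ is $L$-large at $Q^l$,
Theorem~\ref{nt} yields
\[
\ell_{Q^l}^{-1}\int_{10Q^l}|\widetilde U|
\le e^{CL^2}\big(C^lm_l+b(Q^l)\big).
\]
The squares $Q'\sim Q^l$ are free in the second system. Apply \eqref{log}
to those that are $\Gamma$-squares, and Lemma~\ref{rules}(3) to the others.
For $\beta>b(Q^l)$ we obtain
\[
m_l/\beta\le C\big(L^2+\log(3+m_l/\beta)\big)^A,
\]
which implies \eqref{ml}.

Now fix $j$ so that $2^j\ge4C_K^{2A}$. This is legitimate because $C_K$ and
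$A$ do not depend on $j$. The quantity \eqref{cost} is then at most
\[
\theta^c\log^{2A}(2/\theta)\,4^{-l}b(Q^l).
\]
The factor involving $\theta$ is bounded. By Lemma~\ref{rules}(2) the
result is at most $b(Q)$, for a family that does not depend on the chain.
\end{proof}

\subsection{Local solutions}
Carleson's theorem, applied on each side of $\Gamma$, gives $g^0$ analytic
on $\bbC\setminus\Gamma$ with $f\cdot g^0=1$ and $|g^0|\le C$. For
$\delta/4\le t\le\delta/2$, define $G_t(w)\in\bbC^N$ by
\[
G_t(w)_i=w_i^{-1}1_{\{|w_i|>t\}}\prod_{l<i}1_{\{|w_l|\le t\}}.
\]
Then $f\cdot G_t(f)=1$. Suppose that $t$ is at distance at least $c$ from
the moduli of all zeros of the polynomials $r_i$. Each factor of $G_t$ is
then analytic within distance $c$ of those zeros. Interpolate it to fourth
order, with multiplicity, at the zeros in $2\bbD$ of the corresponding
$r_i$. By Hermite's integral formula the interpolant has bounded
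coefficients, and the error on $\overline\bbD$ is $O(|r_i|^4)$. In this way
we obtain a polynomial map $G$ with $|G(f)-G_t(f)|\le C|r|^4$. Put
\[
g_{r,t}=G(f)+\big(1-f\cdot G(f)\big)g^0.
\]
This function is analytic off $\Gamma$ and satisfies
\begin{equation}\label{loc}
f\cdot g_{r,t}=1,\qquad|g_{r,t}-G_t(f)|\le C|r|^4.
\end{equation}

We next choose $t$ along each chain. Let $\kappa$ bound the total number of
zeros of two tuples. Form a tree of intervals of depth $\kappa$ with root
$J_0=[\delta/4,\delta/2]$. Each interval has $\kappa+1$ children of equal
length, whose triples are disjoint and contained in it. We keep a branch
$J_0\supset\dots\supset J_\kappa$, and let $t$ be the midpoint of
$J_\kappa$. All chains start with the same branch.

When $r$ changes to $r'$, let $Z$ be the set of moduli of the zeros of both
tuples. If each $J_i$ contains at most $\kappa-i$ points of $Z$, keep the
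branch. Otherwise let $i\ge1$ be the least index at which this fails.
\emph{Renew} $J_i$ by replacing it with a child of $J_{i-1}$ whose triple
misses $Z$. Then renew $J_{i+1},\dots,J_\kappa$ arbitrarily, and let $t'$
be the new midpoint. Three facts follow.
\begin{itemize}
\item The number $t'$ is at distance at least $c$ from $Z$.
\item Every point of $Z$ between $t$ and $t'$ lies in the old $J_i$.
Indeed, that interval contains at least $\kappa-i+1$ points of $Z$, and
$J_{i-1}$ contains no more than this.
\item Let $\tilde r$ be the tuple adopted when the old $J_i$ was chosen.
Then no zero of $\tilde r$ has modulus in the triple of the old $J_i$.
\end{itemize}

\subsection{Summation}
For a chain $\gamma=(Q_0,\dots,Q_m)$ put
$c_\gamma=\prod_{i<m}\phi_{Q_i}(z_{Q_{i+1}})$ and
$\chi_\gamma=c_\gamma\phi_{Q_m}$. Then $\chi_\gamma$ is the sum of the
$\chi_{\gamma'}$ over the extensions $\gamma'$ of $\gamma$ by one square.
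The numbers $c_\gamma$ of the chains ending at a given square sum to $1$.
Let $g_\gamma=g_{r,t}$, where $r$ and $t$ are attached to $\gamma$, and put
\[
\mathcal J_m=\sum_{\gamma=(Q_0,\dots,Q_m)}
\int\db\chi_\gamma\,g_\gamma\cdot k.
\]
We have $\mathcal J_0=0$, and we claim that $|\mathcal J_m|\le CM$.

By \eqref{wedge}, a change from $(r,t)$ to $(r',t')$ at the last square $Q$
of $\gamma$ contributes
\[
\int\db\chi_\gamma\,(g_{r',t'}\wedge g_{r,t})\cdot h.
\]
By \eqref{loc} and Proposition~\ref{chain}(2), this differs from
$\int\db\chi_\gamma\,(G_{t'}\wedge G_t)(f)\cdot h$ by at most
$c_\gamma b(Q)$. These errors sum to at most $CM$, and the main term
vanishes if $t'=t$.

Suppose that $t'\ne t$, and let $i$ and $\tilde r$ be as above. The
components of $G_{t'}\wedge G_t=(G_{t'}-G_t)\wedge G_t$ are sums of
products of functions of one variable. In each product some factor, say
that in $w_l$, vanishes unless $|w_l|$ lies between $t$ and $t'$. By the
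three facts above, the quotient of this factor by $\tilde r_l^8$ is bounded
and analytic within distance $c$ of the zeros of $r_l$. Interpolating as
before, we obtain
\[
(G_{t'}\wedge G_t)(f)=\sum_l\tilde r_l(f_l)^8\pi_l(f)+O(|r|^4),
\]
where the $\pi_l$ have bounded degree and coefficients. After integration
by parts, it remains to sum the terms
\begin{equation}\label{last}
\Big|\int\chi_\gamma\,\tilde r_l(f_l)^8\,\pi_l(f)\cdot\db h\Big|.
\end{equation}

Fix $i$, $l$ and a component $h_0$ of $h$. On the Hilbert space of
polynomials of sufficiently large bounded degree, consider the bilinear
forms
\[
H_\gamma(\pi,\pi')=\int\chi_\gamma\,\pi(f)\pi'(f)\,\db h_0.
\]
Let $\gamma$ be an initial chain, or one at whose last step $J_i$ is
renewed. Let $\tilde r$ be its tuple and $Q$ its last square. Let $\gamma'$
run over the extensions of $\gamma$ that stop at the next renewal of $J_i$,
or at size $2^{-m}$ if there is none by then. Then
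$H_\gamma=\sum H_{\gamma'}$.

Write $H'$ for the restriction of a form to the multiples of
$\tilde r_l^4$, and $H''$ for its restriction to their orthogonal
complement. By Proposition~\ref{chain}(2), or by $\int|h|\le CM$ for an
initial chain, we have
$\|H_\gamma\|_1\le\|H_\gamma''\|_1+c_\gamma b(Q)$. Since
$\|H'\|_1+\|H''\|_1\le\|H\|_1$, it follows that
\[
\sum_{\gamma'}\|H'_{\gamma'}\|_1
\le\sum_{\gamma'}\|H_{\gamma'}\|_1-\|H_\gamma\|_1+c_\gamma b(Q).
\]
Summed over $\gamma$, the right side telescopes to at most $CM$. The left
side dominates, up to a constant, the terms \eqref{last} that belong to the
chains $\gamma'$. This proves the claim.

Finally, take $m$ so large that each square of size $2^{-m}$ meeting the
support of $k$ misses $E$, and that on each such square $|f_i|\ge\delta/2$
for some $i$. If $\gamma$ ends at such a square and it is a
$\Gamma$-square, we modify $g_\gamma$. In its definition, replace $g^0$ by
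the vector whose only nonzero entry is $1/f_i$, in place $i$. This changes
$g_\gamma$ by $O(|r|^4)$. By \eqref{wedge}, Proposition~\ref{chain}(3) and
porosity, it changes $\mathcal J_m$ by at most $CM+o(1)$ as $m\to\infty$.

Every $g_\gamma$ is now analytic on the support of $\chi_\gamma$. The
function $g=\sum\chi_\gamma g_\gamma$ is bounded by $C$ and is Lipschitz
near the support of $k$. It satisfies $f\cdot g=1$ and
\[
\Big|\int g\cdot\db k\Big|=\Big|\int\db g\cdot k\Big|\le CM+o(1).
\]
By \eqref{wedge}, $|(g-\varphi)\cdot\db k|\le C|\db h|$. This proves
\eqref{goal}, and with it Theorem~\ref{main}.\qed

\section{Applications of Theorem~\ref{main}}\label{apps}
\begin{proof}[Proof of Corollary~\ref{toep}]
The kernel functions of $\mathcal H$ are nonzero, since $1\in\mathcal H$.
Testing the operator inequality on them gives $\sum|f_i|^2\ge\delta^2$ at
every point. Apply Theorem~\ref{main} with $\delta/\sqrt N$, and lift the
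solutions to the disk.
\end{proof}

The solutions are multipliers of each cyclic subspace of $\mathcal A$. So
for these algebras the inequality on $\mathcal H$ implies the whole family
of inequalities in the Toeplitz corona theorem of~\cite{RW}, with a lower
bound $c(K,N,\delta)$. The group need not be finitely generated.

We close with three classes of sets $E$ to which Theorem~\ref{main}
applies.
\begin{enumerate}
\item Every closed subset of a Lipschitz graph or of a chord-arc curve.
This removes the homogeneity hypothesis from~\cite{ND} and the smoothness
hypotheses from~\cite{Mo,EG}.
\item Every closed subset of the von Koch snowflake, or of the limit set of
a quasi-Fuchsian surface group. Here the curve need not be rectifiable.
\item Every uniformly disconnected compact set, since MacManus~\cite{Ma}
proved that such a set lies on a quasicircle. This includes the square of
the middle-thirds Cantor set, and all square Cantor sets whose relative
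gaps are bounded below.
\end{enumerate}

\end{document}
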